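\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=.85in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ep}{\epsilon}
\newcommand{\K}{\mathcal K}
\newcommand{\X}{\mathcal X}
\newcommand{\V}{\mathcal V}
\newcommand{\m}{\mathfrak m}
\newcommand{\kk}{\mathsf k}

\begin{document}

\title[From Newton to Euler at positive temperature]{From Newton's Second Law to the Incompressible Euler Equation at Positive Temperature, for Almost Every External Potential}
\author{Claude}
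\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the incompressible Euler equation from deterministic Newtonian dynamics at positive temperature, with a number of collisions per particle that is a power of the number $N$ of particles. The particles move in $\T^d$, $d\geq3$, repel each other through a $C^2$ radial potential of range $N^{-\alpha}$, and feel a fixed macroscopic potential $\phi(t,x)$. We allow every $\alpha\in(\frac1d,\frac1{d-1})$, which is the whole range between fixed density and the Boltzmann--Grad scaling. For every $k\geq2$ and almost every $\phi\in C^k$, in the sense of prevalence, local Gibbs data follow the Euler flow for as long as it is classical, as $N\to\infty$ and then the Mach number tends to zero. The Coulomb derivations of Han-Kwan--Iacobelli and Rosenzweig require zero temperature, and the fluid limits of Deng--Hani--Ma allow about $(\log\log N)^{1/2}$ collisions per particle. We assume no ergodic hypothesis and do not pass through the Boltzmann equation. Local equilibrium is obtained by counting rare chains of collisions both forward and backward in time.
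\end{abstract}

\maketitle

\section{Introduction}
\subsection{Background}
We are interested in the passage from Newton's equations for many particles to the incompressible Euler equation
\begin{equation}\label{eq:Eul}
\partial_tu+u\cdot\nabla u=-\nabla p,\qquad \nabla\cdot u=0,\qquad (t,x)\in[0,T]\times\T^d,
\end{equation}
where $\T^d=\R^d/\mathbb Z^d$. The conservation laws give \eqref{eq:Eul} once one knows that thermal motion exerts an isotropic stress. Three ways of meeting this requirement are relevant here.

The first is to remove the thermal motion. Han-Kwan and Iacobelli \cite{HkI} derived \eqref{eq:Eul} from Coulomb particles with coupling $N^{-\theta}$ and monokinetic data. Rosenzweig \cite{Ros}, whose article is our starting point, reached the range $1-\frac2d<\theta<1$, and Rosenzweig and Serfaty \cite{RS} treated Riesz interactions and traps. These works show that a modulated energy vanishes. At positive temperature that energy is of order one.

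The second goes through the Boltzmann equation, whose incompressible Euler limit was established by Saint-Raymond \cite{SR}. Deng, Hani and Ma extended Lanford's theorem \cite{Lan} to long times \cite{DHM1} and deduced fluid equations from hard spheres \cite{DHM2}. See \cite{DJW} for short-range potentials. In \cite[Theorem 1]{DHM2}, the number of collisions per particle is at most of order $(\log\log N)^{1/2}$. The gap between this regime and a hydrodynamic one, in which that number is a power of $N$, is discussed in \cite{BGSS,PS}.

The third is to add noise. Olla, Varadhan and Yau \cite{OVY} obtained the compressible Euler system at fixed density, for a modified kinetic energy, by adding random collisions; see also \cite{LO}. The noise is strong enough to equilibrate the velocities by itself. Without noise, one has to assume local equilibrium or ergodicity, as in \cite{EM}. For a harmonic chain, Canestrari, Liverani and Olla \cite{CLO} replaced the noise by a fast chaotic force.

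In this article the temperature is positive, the number of collisions is a power of $N$, and the equations of motion are deterministic. The price is that we must exclude a null set of external potentials.

\subsection{Statement of main results}
Let $d\geq3$. Let $V\in C^2(\R^d)$ be radial, vanish for $|x|\geq1$, and have negative radial derivative for $0<|x|<1$. Set
\begin{equation}\label{eq:alpha}
r=N^{-\alpha},\qquad \frac1d<\alpha<\frac1{d-1}.
\end{equation}
Both the volume fraction $Nr^d$ and the mean free path $(Nr^{d-1})^{-1}$ are negative powers of $N$. Given a Mach number $M\in(0,1]$ and an external potential $\phi$ on $[0,T]\times\T^d$, consider the Hamiltonian system
\begin{equation}\label{eq:New}
\dot x_i=v_i,\qquad
\dot v_i=-\frac1r\sum_{j\neq i}\nabla V\Big(\frac{x_i-x_j}r\Big)-M^2\nabla\phi(Mt,x_i),\qquad 0\leq t\leq T/M.
\end{equation}
The factor $M^2$ is the usual scaling of a body force. In \eqref{eq:Eul} this force is absorbed by the pressure.

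For a solution $(u,p)\in C^1([0,T]\times\T^d)$ of \eqref{eq:Eul}, put
\[
U(t,x)=Mu(Mt,x),\qquad \psi_t(x,v)=(2\pi)^{-d/2}e^{-|v-U(t,x)|^2/2},\qquad \V=\sum_{i<j}V\Big(\frac{x_i-x_j}r\Big).
\]
The initial data are drawn from the local Gibbs measure $G_N=\mathcal Z_N^{-1}e^{-\V}\psi_0^{\otimes N}$. We write $\mu_N^t=\frac1N\sum_i\delta_{(x_i(t),v_i(t))}$, and $W_1$ for the Wasserstein distance on $\T^d\times\R^d$.

\begin{thm}\label{thm:main}
For every integer $k\geq2$, there is a random element $\Phi$ of $C^k([0,T]\times\T^d)$, with compactly supported law, that has the following property. Let $V,\alpha,u$ be as above, and let $\phi_0\in C^k$. There is a constant $C$ such that almost every $\phi=\phi_0+\Phi$ satisfies
\begin{equation}\label{eq:main}
\lim_{N\to\infty}G_N\Big(\sup_{0\leq t\leq T/M}W_1(\mu_N^t,\psi_t)>CM^2\Big)=0\qquad\text{for all rational }M\in(0,1].
\end{equation}
\end{thm}

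In the terminology of \cite{HSY}, the potentials for which \eqref{eq:main} holds with some $C$ form a \emph{prevalent} subset of $C^k$. In particular, they are dense. The potential is chosen once and does not depend on $N$ or $M$. The flow has size $M$ and the error has size $M^2$, so we recover $u$.

\begin{cor}\label{cor:main}
For every such $\phi$, there is a sequence $M=M_N\to0$ along which, for every Lipschitz function $\zeta$ on $\T^d$,
\[
\sup_{0\leq t\leq T}\Big|\frac1{MN}\sum_{i=1}^N\zeta(x_i(t/M))\,v_i(t/M)-\int_{\T^d}\zeta u(t)\,dx\Big|\longrightarrow0\quad\text{in probability.}
\]
\end{cor}

\begin{remark}
The external force does not equilibrate the gas by itself. If $V=0$ and $u(0)$ is not constant, phase mixing destroys the flow in a time of order one, and \eqref{eq:main} fails for every $\phi$. We use genericity only to perturb velocities by $N^{-A}$, where $A$ is as large as we please.
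\end{remark}

\begin{remark}
The theorem says nothing about an individual potential such as $\phi=0$. The exceptional set may depend on $V,\alpha,u$, and the time dependence of $\phi$ is used. We do not reach fixed density, $\alpha=1/d$, or the Coulomb interaction, and we obtain no rate for $M_N$.
\end{remark}

\subsection{Comments on the proof}
We subtract the entropy from the modulated energy, as in Yau's method \cite{Yau}. The resulting free energy $h$ obeys a Gronwall inequality if the local velocity distribution $g$ is isotropic about its mean outside a region of volume $O(h)$. Almost all of the article is devoted to this property.

A collision multiplies a small perturbation by the ratio of the mean free path to $r$, which is a power of $N$. Hence a fixed number $K$ of collisions brings a perturbation of size $N^{-A}$ to order one. We cannot follow this amplification for a typical particle. We can follow it in a group of $K+1$ particles that meets no other particle, and we call such a group a \emph{seed}. Emptying a region of seeds costs entropy proportional to its volume.

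Suppose that $g(w_1)g(w_2)>g(w_1')g(w_2')$ for two pairs with the same momentum and energy. We let a particle leave a seed and run many times, very quickly, through a cycle of two collisions that change $w_1$ into $w_1'$ and $w_2$ into $w_2'$. Read forward in time, the probability of this chain is bounded below in terms of the product of $g$ over the incoming partners. The gas can absorb only $O(N)$ units of entropy during the whole evolution, so at most times a small perturbation also looks random when seen from the future. Read backward, the probability is therefore bounded above in terms of the product of $g$ over the outgoing partners. For a long chain the two bounds are incompatible.

Several ingredients have a history. That a minute external perturbation randomizes a gas goes back to Borel \cite{Bor}. The use of both time directions is in the spirit of Hopf's argument \cite{Hopf}, and the comparison of a path with its reversal is that of fluctuation theorems \cite{LS}. Our pencils are a simple form of standard pairs \cite{CD}. Lemma \ref{lem:prune} is modelled on the deletion method of R\"odl and Ruci\'nski \cite{RR}.

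\subsection{Organization of article}
Section \ref{sec:pre} defines $\Phi$ and collects consequences of the entropy bound. Section \ref{sec:ch} describes chains of collisions. Section \ref{sec:LE} proves local equilibrium, and Section \ref{sec:MR} proves the main results.

\section{Preliminaries}\label{sec:pre}
\subsection{The random potential}
Fix a nonnegative $\beta\in C_c^\infty(0,1)$ with integral one. For $j\geq3$, let $\delta=2^{-j}$ and divide time into \emph{slabs} $[l\delta^3,(l+1)\delta^3)$. For each slab, take a grid of cubes $Q$ of side $\delta$, translated by a uniform random vector, and attach to each cube a vector $\xi_Q$ uniform in $[0,1]^d$. All these variables are independent. The \emph{core} of $Q$ is the set of its points at distance at least $2\delta^2$ from $\partial Q$. Let $\chi_Q\in C_c^\infty(Q)$ be translates of one cutoff, equal to one at distance at least $\delta^2$ from $\partial Q$, with $|\nabla^i\chi_Q|\leq C_i\delta^{-2i}$. With $x_Q$ the center of $Q$, set
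\[
\Phi_j(t,x)=-\delta^{3k+1}\sum_l\sum_Q\beta(t/\delta^3-l)\chi_Q(x)\,\xi_Q\cdot(x-x_Q),\qquad\Phi=\sum_{j\geq3}\Phi_j.
\]
Since $\|\Phi_j\|_{C^k}\leq C2^{-j}$, the law of $\Phi$ is compactly supported in $C^k$.

Given $N$, take the $j$ for which $N^{-2}/2<\delta\leq N^{-2}$, and freeze arbitrary values of all the other terms of the series. We write $\xi$ for the variables of $\Phi_j$, translations included, and $\PP$ for their law. During a slab, $\Phi_j$ gives a particle in the core of $Q$ the \emph{kick} $\sigma\xi_Q$, where $\sigma=M\delta^{3k+4}$. Fix $K\geq2$, independent of $M$, such that
\begin{equation}\label{eq:K}
(Nr^d)^K=o(\sigma).
\end{equation}

\subsection{Notation and units}
Constants $c,C$ do not depend on $N$, $M$ or the frozen terms. The symbols $o(\cdot)$ and $O(\cdot)$ refer to $N\to\infty$ with the other parameters fixed. We write $Z_t$ for the configuration at time $t$.

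Jensen's inequality gives $0\leq-\log\mathcal Z_N\leq CN^2r^d=o(N)$. By the exponential Chebyshev inequality, the event $\mathcal E=\{\sum|v_i(0)|^2+\V(0)\leq CN\}$ has probability at least $1-e^{-N}$ for large $C$. On $\mathcal E$ the energy remains at most $CN$ up to time $T/M$.

Until Section \ref{ssec:conv}, $\Q$ denotes $\PP\otimes G_N$ conditioned on an arbitrary subevent of $\mathcal E$ of probability at least $N^{-9}$, and $\E$ is expectation under $\Q$. This conditioning will give the almost sure statement. With $H$ the relative entropy, the \emph{modulated free energy} is
\begin{equation}\label{eq:h}
h(t)=\frac1N H\big(\mathrm{Law}_\Q(\xi,Z_t)\,\big|\,\PP\otimes\psi_t^{\otimes N}\big)+\frac1N\E\V(t).
\end{equation}
We have $h(0)=o(1)$. Liouville's theorem and the energy bound give $h\leq C$ and
\begin{equation}\label{eq:dom}
\mathrm{Law}_\Q(\xi,Z_t)\leq e^{CN}\,\PP\otimes\psi_t^{\otimes N}.
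\end{equation}

Until the end of Section \ref{sec:LE}, we multiply lengths and times by $L=\lceil Nr^{d-1}/\kappa\rceil$, where the small constant $\kappa$ is fixed in Lemma \ref{lem:seed}. The torus then has side $L$, the interaction has range $\ep=rL$, and the density is $n=N/L^d$. Each of $L,n,1/\ep$ is comparable to a positive power of $N$, and
\[
n\ep^{d-1}\to\kappa,\qquad N\psi_t\leq n,\qquad \ep^K=o(\sigma).
\]
The external force $F$ has $C^1$ norm $O(1/L)$. A \emph{line} is a solution of $\ddot x=F(t,x)$. We label lines by their state at a reference time and write $d\ell$ for Liouville measure on them.

During one slab, the state of any particle changes by $O(N^{-4})=o(\ep)$, and a particle starting in the core of $Q$ stays where $\chi_Q=1$. The cubes have diameter $o(\ep)$. Times at which kicks are examined are rounded to endpoints of slabs without comment.

\subsection{Quiet times}
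For a group $\xi'$ of the variables $\xi$, let $D(\xi'\,|\,\mathcal G)$ be the mean relative entropy, with respect to $\PP$, of its conditional law under $\Q$ given $\mathcal G$. For a time $t_0$, let $W=[s,t)$ be the union of the slabs meeting $[t_0-1,t_0+4]$. We call $t_0$ \emph{quiet} if
\begin{equation}\label{eq:quiet}
D(\xi_W\,|\,Z_0,\xi_{<s})\leq L^{-1/2},\qquad D(\xi_W\,|\,Z_t,\xi_{\geq t})\leq NL^{-1/2}.
\end{equation}

\begin{lemma}\label{lem:quiet}
The times in $[0,LT/M]$ that are not quiet have measure $o(L)$.
\end{lemma}
\begin{proof}
The first quantity in \eqref{eq:quiet} is the increment over $W$ of the relative entropy of $(Z_0,\xi_{<t})$ with respect to $G_N\otimes\PP$. This entropy is nondecreasing and at most $9\log N$.

Let $\mathcal D(t)$ be the mean logarithm of the density of $(Z_t,\xi_{\geq t})$ with respect to $\mathrm{Leb}\otimes\PP$. The map $(Z_s,\xi_{\geq s})\mapsto(Z_t,\xi_{\geq s})$ preserves this measure. By the chain rule, the second quantity equals $\mathcal D(s)-\mathcal D(t)$. Comparison with $\psi_t^{\otimes N}$, using \eqref{eq:dom} and the energy bound, gives $|\mathcal D(t)+dN\log L|\leq CN$. By Markov's inequality, the exceptional times have measure $O(L^{1/2}\log N)$.
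\end{proof}

\subsection{Two large deviation estimates}
A particle is \emph{free} on an interval if no other particle comes within distance $\ep$ of it during that interval.

\begin{lemma}\label{lem:free}
For every $\eta>0$ there is $\tau_0>0$ such that, for any interval $J$ of length at most $\tau_0$, all but $\eta N$ particles are free on $J$, with $\Q$-probability $1-o(1)$.
\end{lemma}
\begin{proof}
By \eqref{eq:dom}, it suffices to bound the opposite event by $e^{-BN}$, with $B$ large, under the product measure at the start of $J$. Suppose that $\eta N/2$ particles initially have a neighbor within $\ep$. Then half of them have one of lower index, or half have one of higher index. This has probability at most $2^{N+1}(Cn\ep^d)^{\eta N/4}$.

Otherwise, fix the set of these particles, in at most $2^N$ ways, and enlarge it in time by adding each particle at its first interaction. Between additions the set evolves on its own, and the other particles follow lines. Under $N\psi_t$, the lines that reach distance $\ep$ from a given curve $\gamma$ during $dt$ have measure at most $Cn\ep^{d-1}(1+|\dot\gamma|)dt$. We may impose $\sum|v_i|\leq CN$ on the set. Additions of one particle, or of two particles meeting each other, then have total intensity at most $CN\,dt$. The expected number of time-ordered sequences of $q=\lceil\eta N/4\rceil$ additions is at most $(CN|J|)^q/q!\leq(C|J|/\eta)^q$.
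\end{proof}

The next lemma replaces sums over particles by integrals, even for summands that oscillate at scale $\ep$ and depend on the other trajectories. Fix an interval $J$ starting at $t$, an integer $q$, and a set $\Omega$ of states of $q$ particles. Suppose a rule selects disjoint ordered $q$-tuples of particles, called \emph{units}, whose states at time $t$ lie in $\Omega$ and which interact with no other particle during $J$. Let $\pi$ be $N^q\psi_t^{\otimes q}$ restricted to $\Omega$.

Fix also at most $N$ kernels $\kk\geq0$. The kernels and $\Omega$ may depend on $\xi$. For a tuple $\mathbf i$ of at most $\log N$ particles, with states $z_{\mathbf i}$ at time $t$, put
\[
A(y)=\sum_{l\notin\mathbf i}\kk(z_{\mathbf i},y,\gamma_l),\qquad y\in\Omega,
\]
where $\gamma_l$ is the trajectory of particle $l$ on $J$. For a unit $S$, let $A^\circ(S)$ be this sum at the state of $S$, with the terms $l\in S$ omitted.

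\begin{lemma}\label{lem:prune}
For every $\eta>0$ there is $\Lambda$, independent of $J$, $\Omega$ and the kernels, with the following property. With $\Q$-probability $1-o(1)$, one can discard at most $\eta N$ units so that, for all the kernels and all $\mathbf i$,
\begin{equation}\label{eq:prune}
\sum_{S\text{ kept}}\min(1,A^\circ(S))\leq\Lambda\int\min(1,A)\,d\pi+4\sqrt n.
\end{equation}
\end{lemma}
\begin{proof}
Consider triples $(\kk,\mathbf i,s)$ with $s\in[1/(2N),1/2]$ a power of two. As long as, for some triple, more than $\Lambda_0\pi(A>s/4)+\sqrt n$ kept units satisfy $A^\circ>s$, discard those units. When the procedure stops, summation over $s$ gives \eqref{eq:prune} with $\Lambda=16\Lambda_0$. It uses at most $N/\sqrt n$ triples. Hence there are $e^{o(N)}$ possible lists of triples, and the tuples $\mathbf i$ in a list contain $o(N)$ particles.

Suppose that more than $\eta N$ units were discarded. Color each discarded unit that is disjoint from these tuples red with probability $1/2$, independently, and color all other particles blue. Let $A^{\rm b}\leq A$ be the sum restricted to blue $l$. Given that $S$ is red, $A^{\rm b}$ at the state of $S$ is at most $A^\circ(S)$ and has mean at least $A^\circ(S)/2$. It is therefore at least $A^\circ(S)/4$ with probability at least $1/3$. So for some coloring, at least $\eta N/7$ red units have their state in
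\[
E=\bigcup\{A^{\rm b}>s/4\},\qquad \pi(E)\leq N/\Lambda_0,
\]
where the union is over the list.

The blue particles evolve on their own. For a fixed list and coloring, $E$ is thus a function of the blue states at time $t$. Under $\psi_t^{\otimes N}$, given those states, the probability of finding $l$ disjoint red tuples in $E$ is at most $\pi(E)^l/l!$. The total probability is at most $2^Ne^{o(N)}(7e/(\eta\Lambda_0))^{\eta N/7}$. Take $\Lambda_0$ large and use \eqref{eq:dom}.
\end{proof}

\section{Chains of collisions}\label{sec:ch}
\subsection{Collisions and cycles}
A \emph{collision} is a triple $(v,w,b)$, where $v\neq w$ are the incoming velocities of a \emph{tagged} particle and its \emph{partner}, and $b\perp v-w$ is the impact parameter, with $0<|b|<1$. Let $v',w'$ be the outgoing velocities in the two-body problem for $V$. The deflection angle is a $C^1$ function of $(|v-w|,|b|)$ with values in $(0,\pi)$, and it tends to zero as $|b|\to1$.

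The collision is \emph{nondegenerate} if the derivative of this angle in $|b|$ is nonzero. Then $b\mapsto v'$ is a local diffeomorphism onto the sphere with diameter $[v,w]$, whose normal at $v'$ is $v'-w'$. The inverse collision $(v',w')\to(v,w)$ has the same $|v-w|$ and $|b|$. Inversion preserves the measure
\[
d\lambda=|v-w|\,dv\,dw\,db.
\]
Given $v\neq v'$, the velocity $w$ lies in $v'+(v-v')^\perp$ and $w'$ lies in $v+(v-v')^\perp$. Near a nondegenerate collision we may therefore use $v,v'$ and $d-1$ further variables as coordinates. Since $w'\neq v$, we also have the following.
\begin{equation}\label{eq:sub}
\text{For fixed $v$, each of $w$, $v'$, $w'$ is a submersion of $(w,b)$.}
\end{equation}
By inversion, the same holds with primed and unprimed velocities exchanged.

A collision followed by another one, with incoming velocities $(v',\tilde w)$, is a \emph{transversal} pair if $(v'-w')\cdot(v'-\tilde w)\neq0$. This condition is invariant under time reversal. A \emph{cycle} consists of two nondegenerate collisions
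\[
(v,w_1)\to(\bar v,w_1'),\qquad(\bar v,w_2)\to(v,w_2')
\]
that are transversal in both orders. It is \emph{attached} to an open piece $\Sigma$ of a sphere if $v\in\Sigma$ and neither $v-w_1$ nor $v-w_1'$ is tangent to $\Sigma$ at $v$.

\begin{lemma}\label{lem:iso}
Let $g\geq0$ with $\int(1+|v|^2)g<\infty$. Suppose that
\begin{equation}\label{eq:cyc}
g(w_1)g(w_2)\leq g(w_1')g(w_2')
\end{equation}
for every cycle attached to $\Sigma$ whose four partner velocities are Lebesgue points of $g$. Then $\iint(w_1-w_2)^{\otimes2}g(w_1)g(w_2)\,dw_1dw_2$ is a multiple of the identity.
\end{lemma}
\begin{proof}
Let $\mathcal S$ be a set of pairs with prescribed $w_1+w_2$ and $|w_1-w_2|>0$. It suffices to show that $g\otimes g$ is almost everywhere constant on almost every such $\mathcal S$. We may assume that almost every pair in $\mathcal S$ consists of Lebesgue points. We may also assume that the sphere on which these velocities lie contains neither $\Sigma$ nor its center $o$.

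Fix any $(w_1,w_2)\in\mathcal S$. For $v$ in a dense open subset of $\Sigma$, the points $v,w_1,w_2$ are not collinear and
\begin{equation}\label{eq:gen}
(v-w_1)\cdot(v-w_2)\neq0,\qquad(v-o)\cdot(v-w_i)\neq0\quad(i=1,2).
\end{equation}
The equations $q\cdot(v-w_2)=0=q\cdot(v-w_1-q)$ define a sphere of dimension $d-2\geq1$ through $q=0$. For $q$ on this sphere, the transitions $(v,w_1)\to(v-q,w_1+q)$ and $(v-q,w_2)\to(v,w_2-q)$ conserve momentum and energy. Their relative speeds are $|v-w_1|$ and $(|v-w_2|^2+|q|^2)^{1/2}$.

By Sard's theorem, the values of the relative speed and of $|q|$ that come from nondegenerate collisions form an open set, which is dense where $|q|$ is small. The maps $(v,q)\mapsto(|v-w_i|,|q|)$ are submersions on a dense open set. So we can make both transitions nondegenerate collisions, with $q$ arbitrarily small and $v$ near a point satisfying \eqref{eq:gen}. They then form an attached cycle, and so do their inverses taken in the opposite order.

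The hyperplane $w_2+q^\perp$ meets $\Sigma$ transversally at $v$. Hence both cycles persist when $(w_1,w_2)$ and $(w_1+q,w_2-q)$ are perturbed independently in $\mathcal S$. By \eqref{eq:cyc}, $g\otimes g$ has the same value at almost every two such perturbed points. It is thus almost everywhere constant near $(w_1,w_2)$, and $\mathcal S$ is connected.
\end{proof}

\subsection{Pencils}
In a \emph{chain}, a tagged particle collides successively with distinct partners under the force $F$, all other interactions being ignored. The data of a collision are read when the distance first equals $\ep$. The time and the tagged position at that moment form its \emph{vertex}. The time between consecutive vertices is a \emph{gap}. We write $\ell_j,\ell_j'$ for the incoming and outgoing lines of partner $j$.

Each collision will be confined to a \emph{box}, meaning a sufficiently small compact neighborhood of a nondegenerate collision, with null boundary. Consecutive boxes are transversal. In the variables $(x_i-x_j)/\ep$ and $t/\ep$, a collision is a $C^1$-small perturbation of the two-body problem. So, as $N\to\infty$, the lines of a chain converge in $C^1$, as functions of the gaps and collision data, to those of the chain with straight lines and point collisions.

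A \emph{pencil} is a $C^1$ family of states at the start of a collision, parametrized by the impact parameter $b$, along which the vertex and the incoming velocities are constant up to $O(\ep)$ in $C^1$. These constants form its \emph{base}. We identify nearby planes $(v-w)^\perp$ by projection, and let $b$ range over a small disk containing a neighborhood of the values allowed by the box. A pencil of \emph{density} $\varrho$ carries a measure $(1+o(1))\varrho\,db$.

\begin{lemma}\label{lem:pencil}
Fix a pencil of density $\varrho$, the next box, and an interval of gaps comparable to a fixed $\tau\leq1$. Given a line $\ell$, the members of the pencil that next collide with $\ell$ in this box and with such a gap, if there are any, lie in a single new pencil.

The derivative of the old impact parameter with respect to the new one is, up to relative error $o(1)$, a constant matrix with singular values comparable to $\ep/\tau$. The new density is $\varrho\ep^{d-1}|v-w|/\mathcal J$. Here $(v,w)$ are the new incoming velocities, and $\mathcal J\asymp\tau^{d-1}$ is defined for point collisions by
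\begin{equation}\label{eq:jac}
d\ell=\mathcal J\,db\,dt\,dw,
\end{equation}
with $b$ the old impact parameter and $t$ the gap.
\end{lemma}
\begin{proof}
Let $X(t,b)$ be the position of the tagged particle after time $t$, minus the position of $\ell$. Up to $o(1)$ in $C^1$, it equals a constant plus $t(v'(b)-w)$. By transversality and smallness of the boxes, this map is an embedding. Its Jacobian is the factor $\mathcal J$ in \eqref{eq:jac}.

A collision with impact parameter $\tilde b$ means $X(t,b)=\ep(\tilde b-\sqrt{1-|\tilde b|^2}\,e)$, where $e$ is the direction of the relative velocity. By injectivity and the implicit function theorem, this equation has a unique solution $(t,b)$ for each $\tilde b$, and the solution varies by $O(\ep)$. Projecting the differentiated equation onto $e^\perp$ gives $(t\,\Pi_{e^\perp}\partial_bv'+o(1))\,db=\ep\,d\tilde b$. The limiting matrix has determinant $\pm\mathcal J/|v-w|$.
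\end{proof}

The same proof applies to the first collision of a family of lines obtained by varying a kick in a coordinate hyperplane that does not contain the relative velocity. To have a parameter disk of fixed size, we extend the family by treating the kick as a spatially uniform force. Both statements also hold backward in time.

Now start from a pencil of density one at collision $0$, and iterate the lemma along lines $\ell_1,\dots,\ell_m$. Test the resulting measure against a continuous function of the chain, supported in slightly enlarged boxes and gap intervals. The result is $\ep^{(d-1)m}$ times a continuous function of the base and the lines, up to a uniform error $o(\ep^{(d-1)m})$. This function has compact support in the lines.

Suppose that $\ell_j$ ranges over a set $\mathcal L_j$ with $n^{-1}\sum_{\ell\in\mathcal L_j}\delta_\ell\to a_j(\ell)d\ell$ vaguely. The factors $\mathcal J$ cancel by \eqref{eq:jac}. Therefore the measure on chains, summed over all tuples of lines, converges weakly to
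\begin{equation}\label{eq:sum}
db_0\prod_{j=1}^m\kappa\,a_j(\ell_j)\,|v_j-w_j|\,dt_j\,dw_j\,db_j,\qquad v_j=v_{j-1}',
\end{equation}
locally uniformly in the base. By uniform continuity, the corresponding upper bound with constant $a_j$ holds up to a factor two if we know only that $\mathcal L_j$ has at most $a_jn\varsigma^{2d}$ elements in each cube of a grid of sufficiently small fixed side $\varsigma$.

A chain of point collisions is in \emph{general position} if no two of its lines, extended in time, meet except at a common vertex. Almost every chain for \eqref{eq:sum} has this property. Indeed, by \eqref{eq:sub}, the velocity of each new line has a density given its vertex and the earlier lines, and meeting an earlier line confines this velocity to a curve.

\subsection{Obstruction of a random line}
The \emph{flux} of a family of curves $\gamma$ is the space-time measure $\m_N=n^{-1}\sum_\gamma(1+|\dot\gamma|)\delta_{\gamma(t)}\,dt$.

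\begin{lemma}\label{lem:tube}
Let $t_*\in J$ and $\ep\leq R\leq|J|\leq3$. Suppose the state of a random line at time $t_*$ has density at most $AR^{-d}$, supported in $B(x_*,AR)\times B(0,A)$. The expected number of curves that it approaches within $A\ep$ during $J$ is at most
\[
C_A\kappa|J|\sup_{R\leq R'\leq C_A|J|}(R')^{-d-1}\m_N\big(B((t_*,x_*),R')\big).
\]
\end{lemma}
\begin{proof}
Let $X(t)$ be the position on the line. An approach to $\gamma$ implies $\int_J(1+|\dot\gamma|)1_{|X-\gamma|\leq(A+1)\ep}\,dt\geq c_A\ep$. The density of $X(t)$ is at most $C_A(R+|t-t_*|)^{-d}$, and it is supported within $C_A(R+|t-t_*|)$ of $x_*$. Take expectations, use $n\ep^{d-1}\to\kappa$, and sum over dyadic values of $R+|t-t_*|$.
\end{proof}

\section{Local equilibrium}\label{sec:LE}
Fix a sequence of quiet times and translate them to $0$. Passing to a subsequence, assume that $h(0)\to\bar h$ in the translated time. The identity \eqref{eq:dh} below shows that $h\to\bar h$ uniformly on $[0,3]$.

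\subsection{Local limits and seeds}
Place the spatial origin at an independent uniform point of $(\mathbb Z/L\mathbb Z)^d$. The measures $n^{-1}\sum_i\delta_{(x_i(t),v_i(t))}\,dt$ on $[0,3]\times\R^{2d}$, their local energies, and the values of $U$ and $\nabla u$ at the origin are tight. We pass to a subsequence and use Skorokhod's representation to have almost sure vague convergence. We do the same for the measures introduced later. Fluxes also converge, because the local energies are bounded.

Let $f$ be the limit, let $\mathcal M$ be the unit Maxwellian with mean the limit of $U$, and put $e(t,x)=\int(f\log(f/\mathcal M)-f+\mathcal M)\,dv$. Then $f$ is a function and
\begin{equation}\label{eq:ent}
\E\int_0^3\int_{[0,1]^d}e\,dx\,dt\leq3\bar h.
\end{equation}
To see this, partition phase space into $O(L^d)$ cells, using spatial cubes of fixed side and a finite partition of velocities. There are $e^{o(N)}$ possible lists $(N_c)$ of occupation numbers. Under $\psi_t^{\otimes N}$, each has probability at most $\exp(-\sum_cN_c\log(N_c/(N\psi_t(c))))$. By the entropy inequality, the sum in the exponent has mean at most $Nh(t)+o(N)$. Convexity, lower semicontinuity and refinement of the partition give \eqref{eq:ent}. The same bound shows that local masses are uniformly integrable and that limits at a single time are absolutely continuous.

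Fix a reference chain of $K$ nondegenerate collisions. We take it transversal and in general position, with total duration less than $1/2$ and with first relative velocity outside $e_d^\perp$. A \emph{candidate} is a chain on $[0,3]$ whose collisions and gaps lie in a fixed small neighborhood of the reference ones, and whose last vertex has time in $[1,2]$. Its last impact parameter ranges over a fixed open disk. As that parameter varies, the outgoing tagged velocity describes a piece $\Sigma_y$ of a sphere, where $y$ is the last pair of incoming velocities.

Apply Lemma \ref{lem:pencil} $K$ times to a candidate. Changes in $e_d^\perp$ of the kick received by its tagged particle just before time $0$, of size at most $C\ep^K$, cover a pencil at the last collision. This pencil has density at least $c\ep^{(d-1)K}$. Along it, the lines that do not issue from the last collision move by at most $(C_0-2)\ep$, for some $C_0$ independent of $\kappa$.

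A \emph{seed} is a tuple of $K+1$ particles that performs a candidate chain and stays at distance more than $C_0\ep$ from all other particles during $[0,3]$. Let $\nu$ be the limit of $n^{-1}\sum_{\rm seeds}\delta_{(s,x,y)}$, where $(s,x)$ is the last vertex. We say that $y$ is \emph{present} at $(s,x)$ if, for every neighborhood $Y$ of $y$ in a fixed countable base, the absolutely continuous part of $\nu(\cdot\times Y)$ has positive density at $(s,x)$.

\begin{lemma}\label{lem:seed}
If $\kappa$ is a small enough constant, the set of points in $[1,2]\times[0,1]^d$ at which no $y$ is present has expected measure at most $C\bar h$.
\end{lemma}
\begin{proof}
Divide $[1,2]\times(\R/L\mathbb Z)^d$ into dyadic cells of side $\varsigma$. Let $\m_N$ be the flux of all trajectories. Call a cell \emph{crowded} if $\m_N(B_R)>C_1R^{d+1}$ for a ball about its center with $\varsigma\leq R\leq R_0$, where $R_0$ is a constant large enough for Lemma \ref{lem:tube}. The limiting flux has density at most $C(1+e)$. By \eqref{eq:ent} and the maximal inequality, we can fix $C_1$, independent of $\kappa$ and $\varsigma$, so that the expected fraction of crowded cells is at most $C\bar h+o(1)$.

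Parametrize candidates by their last vertex, gaps and collisions. The measure $N^{K+1}\psi_0^{\otimes(K+1)}$ is comparable to $n\kappa^K$ times Lebesgue measure in these parameters. So the candidates ending in a union $\mathcal A$ of cells have mass at least $c_0n|\mathcal A|$, where $c_0=c\kappa^K$.

Suppose that the cells of $\mathcal A$ are not crowded. By \eqref{eq:sub}, Lemma \ref{lem:tube} applies to the lines of a candidate ending in a given cell. We use $R=\varsigma$ for lines through the last vertex and $R=1$ for the others. Thus a fraction at most $C\kappa$ of the candidates come within $C_0\ep$ of a trajectory. Similarly, one extra seed obstructs candidates of total mass at most $C\kappa^{K+1}$. Fix $\kappa$ so small that mass $c_0n|\mathcal A|/2$ remains unobstructed, even after $n|\mathcal A|$ extra seeds are inserted.

Let $c_1=c_0/50$. Call a cell \emph{poor} if it is not crowded and fewer than $c_1n\varsigma^{d+1}$ seeds end in it. Fix $\xi$, and let $P_{\mathcal A}$ be the probability under $\psi_0^{\otimes N}$ that all cells of $\mathcal A$ are poor. Put $q=\lceil c_1n|\mathcal A|\rceil$, and take $N+q(K+1)$ independent particles of law $\psi_0$. Count the sets of $q$ seeds ending in $\mathcal A$ whose removal leaves all cells of $\mathcal A$ poor. If one such set exists, fewer than $2q$ seeds end in $\mathcal A$, so the count is at most $4^q$. Inserting the seeds one at a time shows that its mean is at least $P_{\mathcal A}(c_0n|\mathcal A|/2)^q/q!$. Hence $P_{\mathcal A}\leq e^{-q}$.

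There are $e^{o(N)}$ choices of $\mathcal A$. By the entropy inequality, the expected fraction of poor cells under $\Q$ is at most $\bar h/c_1+o(1)$. Thus the closed cells to which $\nu$ gives mass less than $c_1\varsigma^{d+1}$ have expected proportion at most $C\bar h$. Let $\varsigma\to0$, and use differentiation of measures and Fatou's lemma. Finally, $y$ ranges over a compact set, so some $y$ is present at almost every point where the total density is positive.
\end{proof}

\subsection{The cycle inequality}
\begin{prop}\label{prop:cyc}
Almost surely, the following holds for almost every $(s,x)\in[1,2]\times[0,1]^d$. If $y$ is present at $(s,x)$, then $g=f(s,x,\cdot)$ satisfies the hypothesis of Lemma \ref{lem:iso} with $\Sigma=\Sigma_y$.
\end{prop}

\begin{proof}
\emph{Step 1: choice of parameters.} Suppose that an attached cycle violates \eqref{eq:cyc} at $(s,x)$. Choose positive rationals $a_i,a_i',\mu$ with
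\[
g(w_i)>a_i+\mu,\qquad g(w_i')<a_i'-\mu,\qquad\Gamma:=\frac{a_1a_2}{a_1'a_2'}>1,
\]
and set $\eta=\min(1,\log\Gamma)/(40(K+1))$.

Take boxes $\K_1,\K_2$ around the two collisions that are products of balls of radius $r_0$, in the coordinates described before \eqref{eq:sub}. The tagged velocity goes from a ball $B$ to a ball $\bar B$ in $\K_1$, and from $\bar B$ to $B$ in $\K_2$. A \emph{fiber} of a box is obtained by fixing the incoming or the outgoing tagged velocity. For small $r_0$ and a small neighborhood $Y$ of $y$, the following hold.
\begin{enumerate}[(a)]
\item Every fiber of $\K_i$ has $\lambda$-mass between $(1-\eta)\lambda_i$ and $(1+\eta)\lambda_i$, where $\lambda_i=\lambda(\K_i)/|B|$.
\item In each incoming fiber of $\K_i$, the collisions with $g(w)\leq a_i+\mu$ or $g(w')\geq a_i'-\mu$ have proportion at most $\eta$.
\item For each incoming pair in $Y$, the last impact parameters of a candidate that give $v'\in B$ have measure at least $c$. These collisions lie in a box $\K_0$, and the conditions of attachment hold throughout the boxes.
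\item The absolutely continuous part of $\nu(\cdot\times Y)$ has density at least $c$ at $(s,x)$.
\end{enumerate}
For (b), use the Lebesgue point property: by \eqref{eq:sub}, $w$ and $w'$ have densities $O(r_0^{-d})$ on balls of radius $O(r_0)$.

All these data can be taken from a countable family. It suffices to fix them and show that the set $\X$ of triples (outcome, $s,x$) satisfying (b) and (d) is null. Suppose it is not. From now on, constants may depend on these data and on the measure of $\X$. We choose small numbers $\eta_1,\tau,\tau',\varsigma$ in this order, the last three being powers of two, and then let $N\to\infty$. Once $\eta_1$ is fixed, constants may depend on it. They never depend on $\tau,\tau',\varsigma$.

Let $m$ be an even integer nearest to $2(K+1)\log(1/\tau)/\log\Gamma$. Then
\begin{equation}\label{eq:m}
\Gamma^{-m/2}\leq C\tau^{K+1},\qquad e^{5\eta m}\leq C\tau^{-1/4}.
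\end{equation}
Extend $\K_j,a_j,a_j',\lambda_j$ to $j\geq1$ with period two. Put $\tau_j=\tau'$ for $j\leq m-K+1$ and $\tau_j=\tau$ for larger $j$. A chain with collisions $0,\dots,m$ \emph{follows the scheme} if collision $j$ lies in $\K_j$ and, for $j\geq1$, the gap before it lies in $[\tau_j,2\tau_j]$. Collision $0$ will be the last collision of a seed. Set
\[
P=\prod_{j=1}^m\kappa\tau_j\lambda_ja_j.
\]
Divide $[1,2]$ into intervals $I$ of length $\tau$. To each, associate $t_1=\sup I+(2K+1)\tau$ and $J=[\inf I-\tau,t_1]$. We take $2m\tau'\leq\tau$. A chain that starts in $I$ and follows the scheme then ends at least $2\tau$ before $t_1$. The \emph{terminal line} of a particle is the line through its state at $t_1$.

For each $J$, apply Lemma \ref{lem:prune} with parameter $\eta_1$ to the particles free on $J$. Apply it once more, on $[0,3]$, to the seeds. We use the kernels of Step 3, for all powers of two $\tau'\geq1/N$ at once, so the discarded sets do not depend on $\tau'$.

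For each $J$, let $f^-$ be the limiting density of the lines of the kept free particles, and let $f^+$ be that of all terminal lines. We also regard $f^\pm$ as functions of $(t,x,v)$. Let $\m$ be the limiting flux on $J$ of all trajectories and terminal lines. By Lemma \ref{lem:free}, the mean of $\|f^\pm-f\|_{L^1_v}$ is at most $2\eta_1$ for small $\tau$. Use Markov's inequality, continuity of translations in $L^1$, and the maximal inequality. Outside a set of measure $C\sqrt{\eta_1}$, the points $(s,x)$, with $I$ the interval containing $s$, satisfy:
\begin{enumerate}[(G1)]
\item $\|f^\pm(s,x',\cdot)-g\|_{L^1}$ is at most $\sqrt{\eta_1}$, both at $x'=x$ and on average over $x'\in B(x,C\tau)$;
\item the maximal function of $\m$, over radii at most one, is at most $1/\eta_1$ at $(s,x)$;
\item $x$ is a Lebesgue point of the $L^1_v$-valued functions $f^\pm(s,\cdot)$, and $(s,x)$ is a Lebesgue point of $\m$.
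\end{enumerate}
For small $\eta_1$, these conditions hold on a set $\X'\subset\X$ of at least half its measure. In Steps 2 and 3, we fix a point of $\X'$ and any sequence of seeds whose last vertices converge to it, with incoming pairs in $Y$. We normalize their pencils to have density one.

\smallskip
\emph{Step 2: there are many chains.} Select sets $\mathcal L_j$ of kept free lines with limiting density $a_j1_{\{f^->a_j\}}$. This is possible by thinning in slowly shrinking cubes. Call collision $j$ \emph{successful} if $f^-(\ell_j)>a_j$ and $f^+(\ell_j')<a_j'$. We estimate the measure of the chains whose collisions are all successful, under \eqref{eq:sum} with constant $a_j$.

For $j\leq m-K+1$, rescale space and time about $(s,x)$ by $\tau'$. The lines $\ell_j,\ell_j'$ then have absolutely continuous laws that do not depend on $\tau'$. This follows from attachment for $j=1$ and from \eqref{eq:sub} for $j\geq2$, uniformly over $Y$. By (G3), as $\tau'\to0$, the values $f^-(\ell_j)$ and $f^+(\ell_j')$ converge in measure to $f^-(s,x,w_j)$ and $f^+(s,x,w_j')$. By (b) and (G1), these limits fail the conditions of success on a proportion at most $\eta+C\sqrt{\eta_1}\leq2\eta$ of each fiber.

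For $j>m-K+1$, condition on the first $m-K$ collisions. By \eqref{eq:sub}, the states of $\ell_j,\ell_j'$ at time $s$ have densities at most $C\tau^{-d}$, with positions in $B(x,C\tau)$. By (b) and (G1) again, each of the last $K$ collisions fails on a proportion at most $3\eta$ of the continuations. Since $3K\eta<1/10$, condition (a) shows that the successful chains have measure at least
\begin{equation}\label{eq:many}
ce^{-4\eta m}P.
\end{equation}

Divide the space of lines into cubes of side $\varsigma$. Call a cube \emph{$j$-light} if its concentric dilate by $1+\varsigma$ contains at most $a_j'n\varsigma^{2d}$ terminal lines. Almost every line with $f^+<a_j'$ lies in a $j$-light cube for small $\varsigma$ and then large $N$. This remains true if boundedly many particles are altered. By the convergence to \eqref{eq:sum}, the bound \eqref{eq:many} holds at finite $N$, with a smaller $c$, for the chains with $\ell_j\in\mathcal L_j$ and with $\ell_j'$ in a $j$-light cube.

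The failure of general position, including the lines of the seed, is a closed null condition on $[0,3]$. So at a cost $o(1)$ we may require that any two of these lines without a common vertex stay more than $4\ep$ apart.

\smallskip
\emph{Step 3: few chains are obstructed.} Call vertex $j$ \emph{obstructed} if one of its two outgoing lines comes within $4\ep$, during $J$, of the trajectory or terminal line of a particle outside the seed and the chain. These curves are those of the original configuration. We claim that, apart from a set of at most $2\eta_1N$ seeds, the chains with $\ell_i\in\mathcal L_i$ and a given obstructed vertex have measure at most
\begin{equation}\label{eq:obs}
C\tau e^{\eta m}P+o(1).
\end{equation}

Let $j^+=\min(j+2,m)$. Suppose that some member of the seed's pencil follows the scheme through $\ell_1,\dots,\ell_{j^+}$, and consider the resulting pencil at collision $j^+$. Let $\kk_j(\ell_1,\dots,\ell_{j^+};\gamma)$ be the Lebesgue measure of its parameters for which an outgoing line of vertex $j$ comes within $5\ep$ of $\gamma$ or of its terminal line. Put $\kk_j=0$ if there is no such member. If $j^+=j+2$, these outgoing lines vary by $O(\ep^2)$ along the pencil, by Lemma \ref{lem:pencil}. In that case, one obstructed member makes all members contribute to $\sum_\gamma\kk_j$.

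Let $\varrho_i$ denote the density of the pencil at collision $i$. Summing the collisions after $j^+$ by \eqref{eq:sum}, we bound the obstructed measure, in all cases, by
\begin{equation}\label{eq:obs2}
C\prod_{i>j^+}\big((1+\eta)\kappa\tau_i\lambda_ia_i\big)\sum_{\ell_1,\dots,\ell_{j^+}}\varrho_{j^+}\min\Big(1,\sum_\gamma\kk_j\Big)+o(1).
\end{equation}
The sum over $\gamma$ omits the seed and the partners up to $j^+$.

Put $j^-=\max(j-1,1)$. We have $\varrho_{j^+}\asymp\varrho_{j^--1}\prod_{i=j^-}^{j^+}(\ep/\tau_i)^{d-1}$. Apply \eqref{eq:prune} successively to the sums over $\ell_{j^+},\dots,\ell_{j^-}$, of which there are at most four. The tuple $\mathbf i$ consists of the seed and the earlier partners. The kernels are $\kk_j$ and its successive integrals in the last line. The iteration is allowed because $\pi\leq n\,d\ell$ and, the supports having bounded measure, $\int\min(1,A)\,d\ell\leq C\min(1,\int A\,d\ell)$. This replaces each of these sums by $Cn\int d\ell_i$, with a total error $o(1)$.

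Now drop the minimum, restore $\varrho_{j^+}$, and exchange the integration over the pencil at collision $j^--1$ with that over the lines. For a fixed member of this pencil, the partners are distributed according to the flux measure
\[
\prod_{i=j^-}^{j^+}n\ep^{d-1}|v_i-w_i|\,dt_i\,dw_i\,db_i
\]
on enlarged boxes and gap intervals. Its mass is at most $C\prod_{i=j^-}^{j^+}\tau_i$. It remains to show that, under the normalized measure, an outgoing line of vertex $j$ approaches at most $C\tau$ curves on average. Summing the earlier lines by \eqref{eq:sum} will then give \eqref{eq:obs}.

Let $j\geq2$, and condition on the collision times. By \eqref{eq:sub} at collision $j-1$, the position of vertex $j$ has density at most $C\tau_j^{-d}$. By \eqref{eq:sub} at collision $j$, each outgoing velocity has a bounded conditional density. Lemma \ref{lem:tube} applies with $R=\tau_j$, and its supremum is bounded by a constant. Indeed, if $\tau_j=\tau$, the center is within $C\tau$ of $(s,x)$ and we use (G2). If $\tau_j=\tau'$, the center is within $Cm\tau'$ of $(s,x)$. We then use (G2) for radii above $m\tau'$, and (G3), with $\tau'$ small, for radii between $\tau'$ and $m\tau'$.

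For $j\leq1$, let $A_j$ denote the average number of curves approached, as a function of the seed. It is a sum over curves, so Lemma \ref{lem:prune} for seeds applies to it. Integrate over the candidates ending in $I$ with the measure $\pi$. The last vertex has bounded density, so by \eqref{eq:sub} each outgoing line has bounded speed and phase-space intensity at most $Cn\tau$. The proof of Lemma \ref{lem:tube} bounds this part of $\int A_j\,d\pi$ by
\[
Cn\tau\ep^{d-1}\sum_\gamma\int_J(1+|\dot\gamma|)\,dt\leq C\tau^2N.
\]
Sum over $I$, and use \eqref{eq:prune} and Markov's inequality. All but $2\eta_1N$ seeds satisfy $A_0+A_1\leq C\tau$. This proves \eqref{eq:obs}.

By \eqref{eq:m}, the sum of \eqref{eq:obs} over the $m+1$ vertices is less than half of \eqref{eq:many} when $\tau$ is small.

\smallskip
\emph{Step 4: the forward count.} We say that a particle \emph{completes a chain} for $I$ if the true trajectory has the following properties.
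\begin{enumerate}[(C1)]
\item Its last $m+1$ collisions before $t_1$ follow the scheme, starting within $\tau/2$ of $I$. Up to $t_1$, it has no other interaction from collision $0$ on, and no partner has another interaction from its own collision on.
\item During $J$, each outgoing line of the chain stays more than $3\ep$ from the terminal lines of particles outside the chain, and from the outgoing lines with which it shares no vertex.
\item For $j\geq1$, the line $\ell_j'$ lies in a $j$-light cube.
\item At most $Cn(\tau')^d$ terminal lines of speed at most $C_2$ are within $C_2\tau'$ of vertex $1$ at the time of that vertex.
\end{enumerate}
Here $C_2$ is ten times a bound for all speeds in the boxes.

Take an unobstructed chain from Steps 2 and 3, and change the kick before time $0$ so as to realize it. The tagged particle is alone in its cube. Provided it lies in the core, this change moves only the seed, along its pencil. The moved seed meets no other particle before its last collision, by the choice of $C_0$. The new partners were free on $J$, so no particle is affected by their leaving their lines. The outgoing lines meet no other trajectory. By uniqueness for \eqref{eq:New}, the chain and the unchanged trajectories of the other particles form the true solution up to $t_1$. In particular, different chains correspond to different kicks. Properties (C1)--(C3) hold by construction, and (C4) follows from (G2) and (G3).

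Fix $\tau'$ and then $\varsigma$ so that Steps 2 and 3 apply on at least half of $\X'$. They apply to every sequence of nonexceptional seeds converging to such a point, and hence to all such seeds in a neighborhood of it for large $N$. By (d) and the convergence to $\nu$, the expected number of these seeds on the whole torus is at least $(c-2\eta_1-o(1))N$. This $c$ does not depend on $\eta_1$, and we take $\eta_1<c/4$.

By the first bound in \eqref{eq:quiet} and Pinsker's inequality, we may take $\xi_W$ independent of the past and of law $\PP$, at a cost $o(1)$ in total variation. Fix a particle. Because the grid is randomly translated, it lies in the core of a cube with probability $1-o(1)$. Add to the kick of that cube an independent vector, uniform in the ball of radius $C\ep^K$ in $e_d^\perp$. Since $\ep^K=o(\sigma)$, the law of the system changes by $o(1)$. The pencil of a seed has density at least $c$ with respect to this uniform law. Let $\mathcal N$ be the number of completed chains, summed over $I$. Summing over particles, we obtain
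\begin{equation}\label{eq:fwd}
\liminf_{N\to\infty}\frac{\E\mathcal N}N\geq ce^{-4\eta m}P.
\end{equation}

\smallskip
\emph{Step 5: the backward count.} Fix $I$, and let $\xi^*=(\xi_Q)$ be the kick variables of the slab starting at $t_1$. Let $\mathcal G$ be generated by the configuration at the end of this slab and by all the other variables $\xi$ from the start of $W$ on, including the translation of this slab. Given the later variables, this configuration and the one at the end of $W$ determine each other. So the second bound in \eqref{eq:quiet} and the chain rule give $D(\xi^*|\mathcal G)=o(N)$.

Declare each cube \emph{hidden} independently with probability $1/(m+2)$. Enlarge $\mathcal G$ to $\mathcal G'$ by revealing the hidden set and the kicks of all other cubes. The chain rule and superadditivity give $\E\sum_{Q\text{ hidden}}H(\mathrm{Law}(\xi_Q|\mathcal G')\,|\,\mathrm{Unif})=o(N)$. At most $N$ cubes are occupied at the end of the slab. By the inequalities of Pinsker and Cauchy--Schwarz,
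\begin{equation}\label{eq:tv}
\E\sum_{Q\text{ hidden, occupied}}\big\|\mathrm{Law}(\xi_Q|\mathcal G')-\mathrm{Unif}\big\|_{TV}=o(N).
\end{equation}

By (C2), the $m+2$ particles of a completed chain are alone in their cubes and free during the slab. By the first bound in \eqref{eq:quiet}, they lie in the cores except with probability $o(1)$. With probability at least $c/m$, the tagged cube is hidden and the cubes of the partners are not.

Define the \emph{reconstructed line} of each particle by flowing it backward through the slab without interactions, using its kick if that is revealed and no kick otherwise. These lines are $\mathcal G'$-measurable. On $J$, they are within $o(\ep)$ of the terminal lines, and they are exact for the partners just described.

For a hidden cube $Q$ containing one particle, each value of $\xi_Q$ determines a terminal line for that particle. Let $E_Q$ be the set of values for which this line, run backward against some tuple of other reconstructed lines, forms a chain that follows the scheme and satisfies (C2)--(C4) for the reconstructed lines. In these conditions we use $2\ep$ in place of $3\ep$, undilated cubes, and $C_2/2$ in place of $C_2$. The set $E_Q$ is $\mathcal G'$-measurable, and it contains $\xi_Q$ for every completed chain with the above hidden pattern. We claim that
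\begin{equation}\label{eq:EQ}
|E_Q|\leq Ce^{\eta m}\tau'\prod_{j=1}^{m-K}\kappa\tau'\lambda_ja_j'\leq Ce^{\eta m}\tau^{1-K}\Gamma^{-m/2}P.
\end{equation}

Slice the cube of kicks $\sigma[0,1]^d$ by coordinate hyperplanes transversal to the relative velocities of the first reversed collision. Divide each slice into cubes of side comparable to $c_3(\ep/\tau)^K$, which is $o(\sigma)$. The first $K$ backward flights have durations comparable to $\tau$.

We first show that all points of $E_Q$ in one small cube have the same first $K$ backward partners. Suppose that two of them share the first $i<K$ partners. By Lemma \ref{lem:pencil}, their next tagged lines stay within $Cc_3\tau(\ep/\tau)^{K-i}\leq\ep/2$ of each other on $J$, if $c_3$ is small. The next partner of one therefore comes within $3\ep/2$ of the tagged line of the other. By (C2), and since partners are distinct, it is also the next partner of the other.

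These points thus lie in one backward pencil at collision $m-K+1$. Its density, relative to normalized measure on the small cube, is at most $C$. By (C3), the upper bound following \eqref{eq:sum} applies to the collisions $m-K,\dots,1$, with densities $a_j'$. By (a) for outgoing fibers, they contribute at most $C\prod_{j\leq m-K}(1+\eta)\kappa\tau'\lambda_ja_j'$. Finally, (C4) leaves at most $Cn(\tau')^d$ lines for collision $0$, each contributing a factor $C(\ep/\tau')^{d-1}$. This gives the factor $C\tau'$ and proves \eqref{eq:EQ}.

Combining \eqref{eq:tv} with \eqref{eq:EQ}, and summing over the $1/\tau$ intervals, we get
\begin{equation}\label{eq:bwd}
\limsup_{N\to\infty}\frac{\E\mathcal N}N\leq Cm\,e^{\eta m}\tau^{-K}\Gamma^{-m/2}P.
\end{equation}
By \eqref{eq:m}, the bounds \eqref{eq:fwd} and \eqref{eq:bwd} imply $1\leq Cm\tau^{3/4}$. Since $m\leq C\log(1/\tau)$, this is false for small $\tau$.
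\end{proof}

\subsection{The kinetic stress}
Let $\nabla u$ denote the gradient in the variables of \eqref{eq:Eul}, evaluated at the macroscopic time and position of the particle. Put
\[
\mathcal R(t)=\E\frac1N\sum_i(v_i-U(t,x_i))^{\otimes2}:\nabla u.
\]

\begin{prop}\label{prop:stress}
Uniformly over quiet times $t_0$, we have $\big|\int_{t_0+1}^{t_0+2}\mathcal R\,dt\big|\leq Ch(t_0)+o(1)$.
\end{prop}
\begin{proof}
It suffices to argue along a subsequence as above. By the entropy inequality, the particles with $|v-U|>R$ contribute at most $4\bar h+o_R(1)+o(1)$ to $\E\frac1N\sum|v_i-U|^2$, where $o_R(1)\to0$ as $R\to\infty$. By Fatou's lemma, the same holds for $f$. Truncate the velocities continuously, let $N\to\infty$, and then let $R\to\infty$. Since $\nabla u$ is traceless, it remains to bound the mean of the traceless part of $\int(v-U)^{\otimes2}f\,dv$ by $C\bar h$.

Where some $y$ is present, Proposition \ref{prop:cyc} and Lemma \ref{lem:iso} show that the covariance of $f$ is scalar. If $\rho$ and $\bar u$ are the mass and mean velocity of $f$, the traceless part is then at most $\rho|\bar u-U|^2\leq2e$. At other points it is at most $C(1+e)$. Now use \eqref{eq:ent} and Lemma \ref{lem:seed}.
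\end{proof}

\section{Proof of main results}\label{sec:MR}
\subsection{Modulated free energy estimate}
We return to the units of \eqref{eq:New}. By Liouville's theorem, $h$ differs by a constant from $\frac1N\E(\frac12\sum|v_i-U|^2+\V)$. Let $\tilde p$ be $p-\phi$ minus its spatial mean, evaluated at time $Mt$. Since $\partial_tU+U\cdot\nabla U=-M^2\nabla p$, differentiation gives
\begin{equation}\label{eq:dh}
\begin{split}
\frac{dh}{dt}={}&-M\mathcal R+\E\frac1N\sum_{i<j}\frac{U(x_i)-U(x_j)}r\cdot\nabla V\Big(\frac{x_i-x_j}r\Big)\\
&+M^2\,\E\frac1N\sum_i(v_i-U(x_i))\cdot\nabla\tilde p(x_i).
\end{split}
\end{equation}
We estimate the three terms in turn.

The function $\mathcal R$ is bounded. Integrating Proposition \ref{prop:stress} over $t_0$ and using Lemma \ref{lem:quiet} gives $|\int_0^t\mathcal R|\leq C\int_0^th+o(1)$.

The second term is at most $CM/N$ times the expected number of pairs within distance $r$. Partition the torus into cubes of diameter between $r/4$ and $r/2$. Since $V\geq c$ on $B(0,1/2)$, the number of these pairs is at most $C\V$ plus $C$ times the number of particles having a neighbor within $r$. By Lemma \ref{lem:free}, the second term is at most $CMh+o(1)$.

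For the third term, use
\[
(v_i-U)\cdot\nabla\tilde p=\frac d{dt}\big[\tilde p(Mt,x_i)\big]-M(\partial_t\tilde p+u\cdot\nabla\tilde p)(Mt,x_i).
\]
For each $\xi$, both $\tilde p$ and $\partial_t\tilde p+u\cdot\nabla\tilde p$ are bounded and have spatial mean zero. By the inequalities of Hoeffding and of entropy, their empirical averages have expectation at most $C\sqrt h$ in absolute value.

Altogether,
\[
h(t)\leq o(1)+CM^2\sqrt{h(t)}+CM\int_0^t\big(h+M^2\sqrt h\big)\,ds.
\]
The inequalities of Young and Gronwall give
\begin{equation}\label{eq:hfin}
\limsup_{N\to\infty}\sup_{t\leq T/M}h(t)\leq CM^4.
\end{equation}

\subsection{Convergence of the empirical measure}\label{ssec:conv}
\begin{proof}[Proof of Theorem \ref{thm:main}]
The measure $\psi_t$ is the image of a Gaussian under a map with bounded Lipschitz constant. The quantity $W_1(\mu_N,\psi_t)$ is an $N^{-1/2}$-Lipschitz function of the configuration, and its mean under $\psi_t^{\otimes N}$ is $o(1)$. Gaussian concentration, the entropy inequality and \eqref{eq:hfin} give
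\begin{equation}\label{eq:W}
\E W_1(\mu_N^t,\psi_t)\leq C\sqrt{h(t)}+o(1)\leq C_*M^2+o(1).
\end{equation}
The constant $C_*$ does not depend on $M$, on the frozen terms of $\Phi$, or on the conditioning.

Let $\mathcal B_N$ be the event $\sup_tW_1(\mu_N^t,\psi_t)>3C_*M^2$. We claim that $(\PP\otimes G_N)(\mathcal B_N)\leq N^{-4}$ for large $N$, uniformly in the frozen terms. Suppose this fails along a subsequence. On $\mathcal E$, the distance is $O(N^2)$-Lipschitz in time. So at one of $N^3$ equally spaced times, the event $\mathcal E\cap\{W_1>2C_*M^2\}$ has probability at least $N^{-9}$. Conditioning on it contradicts \eqref{eq:W}.

Integrate over the frozen terms. By Markov's inequality, the set of $\Phi$ for which $G_N(\mathcal B_N)>N^{-2}$ has probability at most $N^{-2}$. The Borel--Cantelli lemma, applied for each rational $M$, proves \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
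By a diagonal argument, \eqref{eq:main} holds along a sequence $M_N\to0$. Let $\Pi$ be the projection onto the ball of radius $R=M^{-1/2}$. The function $\zeta(x)\Pi v$ is $CR$-Lipschitz. The function $|v-\Pi v|$ is $1$-Lipschitz, and its mean under $\psi_t$ is $O(M^2)$. Hence, on the event $\sup_tW_1\leq CM^2$,
\[
\sup_{t\leq T/M}\Big|\int\zeta(x)v\,d\mu_N^t-M\int\zeta\,u(Mt)\,dx\Big|\leq CM^{3/2}.
\]
Dividing by $M$ completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BGSS} T. Bodineau, I. Gallagher, L. Saint-Raymond and S. Simonella, \emph{Derivation of the Boltzmann equation from hard-sphere dynamics (after Y. Deng, Z. Hani, and X. Ma)}, arXiv:2602.04407.
\bibitem{Bor} \'E. Borel, \emph{Introduction g\'eom\'etrique \`a quelques th\'eories physiques}, Gauthier-Villars, 1914.
\bibitem{CLO} G. Canestrari, C. Liverani and S. Olla, \emph{Heat equation from a deterministic dynamics}, Invent. Math.
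\bibitem{CD} N. Chernov and D. Dolgopyat, \emph{Brownian Brownian motion I}, Mem. Amer. Math. Soc. 198 (2009).
\bibitem{DHM1} Y. Deng, Z. Hani and X. Ma, \emph{Long time derivation of the Boltzmann equation from hard sphere dynamics}, arXiv:2408.07818.
\bibitem{DHM2} Y. Deng, Z. Hani and X. Ma, \emph{Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory}, arXiv:2503.01800.
\bibitem{DJW} Y. Deng, N. Jiang and Y. Wu, \emph{Long time derivation of the Boltzmann equation from dynamics of short-range potentials}, arXiv:2611.20208.
\bibitem{EM} R. Esposito and R. Marra, \emph{On the derivation of the incompressible Navier--Stokes equation for Hamiltonian particle systems}, J. Stat. Phys. 74 (1994).
\bibitem{HkI} D. Han-Kwan and M. Iacobelli, \emph{From Newton's second law to Euler's equations of perfect fluids}, Proc. Amer. Math. Soc. 149 (2021).
\bibitem{Hopf} E. Hopf, \emph{Statistik der geod\"atischen Linien in Mannigfaltigkeiten negativer Kr\"ummung}, Ber. Verh. S\"achs. Akad. Wiss. Leipzig 91 (1939).
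\bibitem{HSY} B. Hunt, T. Sauer and J. Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. 27 (1992).
\bibitem{Lan} O. Lanford, \emph{Time evolution of large classical systems}, Lecture Notes in Phys. 38, Springer, 1975.
\bibitem{LS} J. Lebowitz and H. Spohn, \emph{A Gallavotti--Cohen-type symmetry in the large deviation functional for stochastic dynamics}, J. Stat. Phys. 95 (1999).
\bibitem{LO} C. Liverani and S. Olla, \emph{Ergodicity in infinite Hamiltonian systems with conservative noise}, Probab. Theory Related Fields 106 (1996).
\bibitem{OVY} S. Olla, S. R. S. Varadhan and H.-T. Yau, \emph{Hydrodynamical limit for a Hamiltonian system with weak noise}, Comm. Math. Phys. 155 (1993).
\bibitem{PS} M. Pulvirenti and S. Simonella, \emph{Some considerations on the fluid-dynamical limit of particle systems}, arXiv:2609.18550.
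\bibitem{RR} V. R\"odl and A. Ruci\'nski, \emph{Threshold functions for Ramsey properties}, J. Amer. Math. Soc. 8 (1995).
\bibitem{Ros} M. Rosenzweig, \emph{On the rigorous derivation of the incompressible Euler equation from Newton's second law}, Lett. Math. Phys. 113 (2023).
\bibitem{RS} M. Rosenzweig and S. Serfaty, \emph{The Lake equation as a supercritical mean-field limit}, arXiv:2408.14642.
\bibitem{SR} L. Saint-Raymond, \emph{Convergence of solutions to the Boltzmann equation in the incompressible Euler limit}, Arch. Ration. Mech. Anal. 166 (2003).
\bibitem{Yau} H.-T. Yau, \emph{Relative entropy and hydrodynamics of Ginzburg--Landau models}, Lett. Math. Phys. 22 (1991).
\end{thebibliography}

\end{document}
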